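\documentclass{article}
\usepackage{latexsym,amsmath,amssymb}

\newenvironment{proof}{{\em Proof.}}{\hfill $\Box$ \\}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Full Implementation by Finite Mechanisms \\ without Money}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study which social choice correspondences can be implemented, exactly and with respect to all mixed equilibria, by a finite mechanism which may use lotteries but needs no money. Suppose that no agent ever ranks a selected outcome last. Suppose also that either there are at least three agents with generic preferences, or there is a commonly worst outcome and never a commonly best one. We show that a finite one-shot mechanism exists if and only if the correspondence is Maskin monotonic. Under subgame-perfect equilibrium, a finite mechanism exists if and only if the correspondence respects unanimity on its range, and two stages suffice. In these environments, therefore, the integer games of classical implementation theory are dispensable. They are not dispensable in general: we give a rule for three agents with strict preferences which satisfies the hypotheses of Maskin's theorem but is implemented by no finite mechanism.
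\end{abstract}

\section{Introduction}

A voting procedure or an auction can be written down as a program in which some of the assignments are made by self-interested agents. Pauly \cite{Pauly} developed this idea into a programming language, MPL, together with a Hoare calculus. He points out that finite domains of computation are attractive for automatic verification. He also points out that his notion of correctness is weak, since it asks only that {\em some} equilibrium produce the intended outcome. This leads to a question which precedes any attempt at verification. For which specifications is there a program over a finite domain {\em all} of whose equilibria are correct?

In game theory this is a long-standing problem. Maskin \cite{Maskin} showed that monotonicity is necessary for Nash implementation, and that with three or more agents it is sufficient in the presence of no veto power. Moore and Repullo \cite{MR88} and Abreu and Sen \cite{AS} obtained corresponding results for subgame-perfect equilibrium. Lotteries allow the hypotheses to be weakened \cite{BO,Bochet,Vartiainen}. The general constructions, however, dispose of an unwanted strategy profile by letting the agent who names the largest integer choose the outcome. The resulting message spaces are infinite, and the usual finite substitute, the modulo game, has unwanted mixed equilibria. Jackson \cite{Jackson} criticised these devices and showed, by an example with two agents, that finite mechanisms can be strictly weaker once mixed strategies are admitted.

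The known general remedies change either the goal or the setting. Abreu and Matsushima \cite{AM92} use finite mechanisms and small fines, but obtain the intended outcome only with high probability. Exact results are available when weakly dominated strategies are excluded and agents can be punished individually \cite{AM94,JPS}. The closest result to ours is due to Chen, Kunimoto, Sun and Xiong \cite{CKSX}: if utility is quasi-linear and the designer can use lotteries and monetary transfers, then a social choice function is implementable in mixed Nash equilibrium by a finite mechanism exactly when it is monotonic. Transfers also yield finite mechanisms for subgame-perfect implementation \cite{MR88,CHKSW}. Without transfers, Chatterji, Kunimoto and Ramos \cite{CKR} construct finite mechanisms under a further condition, but they allow unwanted mixed equilibria as long as these are worse for the agents than the intended outcome.

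This paper gives exact characterisations which need no transfers, admit no unwanted equilibria, and cover correspondences as well as functions. Section \ref{mechanisms} defines finite mechanisms. Section \ref{correctness} states our assumptions, which are the familiar no-worst-alternative condition together with one of two conditions on the environment. The first of these holds for generic preferences of three or more agents, and the second is typical of economic problems with two or more agents. Under these assumptions, section \ref{oneshot} proves that monotonicity is necessary and sufficient for implementation by a finite one-shot mechanism (theorem \ref{nash}). Section \ref{multistage} proves that with several stages, unanimity is necessary and sufficient (theorem \ref{spe}). Finally, section \ref{examples} solves Solomon's dilemma without fines and shows that neither assumption can simply be dropped. In particular, Maskin's theorem as it stands is false for finite mechanisms (theorem \ref{counter}).

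\section{Finite Mechanisms}
\label{mechanisms}

We are given a set of agents $N=\{1,\ldots,n\}$ and a finite set of outcomes $A$, on which no structure is assumed. Let $\Delta$ be the set of lotteries over $A$, each outcome being identified with the lottery which selects it for sure.

A {\em finite mechanism} is a finite tree whose leaves are labelled with lotteries. At every other node the agents choose simultaneously from finite sets of messages, and their choices, which are then observed by all, determine the next node. These are the games of almost perfect information generated by loop-free MPL programs over a finite domain, with lotteries as outcomes. A mechanism is {\em one-shot} if the root is the only node at which choices are made. It is then given by message sets $M_i$ and a function $g:M_1\times\cdots\times M_n\to\Delta$.

\subsection*{Preferences and Equilibria}

A {\em preference} is a function $u:A\to[0,1]$ with minimum $0$ and maximum $1$, extended linearly to $\mathbb{R}^A$. Every expected-utility ordering of $\Delta$ other than complete indifference has exactly one such representation. A {\em state} is a profile $\theta=(\theta_1,\ldots,\theta_n)$ of preferences. A lottery $y$ is {\em best} for $i$ at $\theta$ if $\theta_i(y)=1$, and {\em worst} if $\theta_i(y)=0$. A lottery with full support is never best or worst. A {\em bloc} at $\theta$ is an equivalence class of agents under the relation $\theta_i=\theta_j$.

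An {\em environment} consists of $N$, $A$ and a finite set $\Theta$ of states. The agents know the actual state, while the designer knows only $\Theta$. Agents may randomise independently at every node, and the {\em outcome} of a strategy profile is the lottery over $A$ which it induces. By an {\em equilibrium} at $\theta$ we mean a subgame-perfect equilibrium in such strategies. For a one-shot mechanism this is just a mixed Nash equilibrium. By Nash's theorem and backward induction, every finite mechanism has an equilibrium at every state.

\section{Mechanism Correctness}
\label{correctness}

\subsection{Full Implementation}

A {\em social choice correspondence} $F$ assigns to every $\theta\in\Theta$ a finite nonempty set $F(\theta)\subseteq\Delta$. The usual case $F(\theta)\subseteq A$ is included. We write $B=\bigcup_\theta F(\theta)$ for the range of $F$. A mechanism {\em implements} $F$ if, for every $\theta$, the set of outcomes of its equilibria at $\theta$ equals $F(\theta)$.

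The correspondence $F$ is {\em monotonic} \cite{Maskin} if, whenever $b\in F(\theta')\setminus F(\theta)$, there are an agent $i$ and a lottery $y$ with
\[ \theta'_i(y)\leq\theta'_i(b) \quad\mbox{and}\quad \theta_i(y)>\theta_i(b). \]
It is {\em unanimous} if every $b\in B$ which is best for all agents at $\theta$ belongs to $F(\theta)$. Every monotonic correspondence is unanimous.

\subsection{Two Assumptions}

Our first assumption concerns the correspondence, and is known as {\em no worst alternative} (see, e.g., \cite{BMT}).
\begin{quote}
(NWA) \ $\theta_i(b)>0$ for all $\theta\in\Theta$, $b\in F(\theta)$ and $i\in N$.
\end{quote}
It holds automatically if there is an outcome, never selected, which everybody always ranks strictly last. Our second assumption is that the environment satisfies at least one of the following.
\begin{quote}
(D) \ No two blocs, taken at the same state or at different states, have union $N$; and at each state at most one outcome is best for all agents.

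\medskip
(W) \ Some outcome $w$ is worst for all agents at all states; and at no state is an outcome best for all agents.
\end{quote}
Either condition implies that $n\geq2$ and that there are at least two blocs at every state.

Condition (D) asks for diversity of preferences. It holds if preferences over $A$ are strict and every bloc is a strict minority. In particular, if $n\geq3$ and $|A|\geq3$, it holds with probability one when the agents' utilities are drawn from a density. Agents may still agree completely on the ranking of $A$.

Condition (W) is a form of the bad-outcome assumption of \cite{MR90}, and it puts no bound on the size of blocs other than $N$ itself. In an allocation problem, $w$ may be the outcome in which nobody receives anything. A finite quasi-linear environment falls under (W) once we include among its outcomes a large fine on everybody and, for each agent, a large payment to that agent alone.

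\section{One-Shot Mechanisms}
\label{oneshot}

Throughout this section we fix an environment satisfying (D) or (W); if both hold, we treat it as a case of (D). In sections \ref{lotteries} to \ref{elicitation} we also fix a monotonic $F$ satisfying (NWA).

The mechanism has two layers. In the first, each agent makes an announcement. If the announcements agree on a lottery, this lottery is carried out and nothing else matters. Otherwise there is a dispute, which goes to arbitration. We begin by designing the arbitration as though the designer knew the state. The second layer then elicits the state, but only when a dispute has positive probability.

\subsection{Lotteries}
\label{lotteries}

Let $U$ be the set of preferences occurring in states of $\Theta$, and let $H=\{x\in\mathbb{R}^A \mid \sum_a x_a=0\}$. The first lemma supplies rewards and punishments tailored to a preference. These are the dictator lotteries of \cite{AM92} and the player-specific punishments of \cite{ADS}.

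\begin{lemma}[Separation]
\label{separation}
There are lotteries $d(u)$ and $z(u)$, for $u\in U$, such that for all $u\neq u'$ in $U$,
\[ u(d(u))>u(d(u')) \quad\mbox{and}\quad u(z(u))<u(z(u')). \]
Moreover, for $u\neq u'$ there is some $x\in H$ with $u(x)>0>u'(x)$.
\end{lemma}
\begin{proof}
Let $\bar u$ be the unit vector in the direction of the orthogonal projection of $u$ onto $H$. Since preferences are normalised, $u\neq u'$ implies $\bar u\neq\bar u'$, and hence $\bar u\cdot\bar u'<1$. Obtain $d(u)$ by adding $\rho\bar u$ to the uniform lottery and $z(u)$ by subtracting it, for a small $\rho>0$. Take $x=\bar u-\bar u'$.
\end{proof}

Call a lottery $y$ {\em regular} if it has full support and $\theta_i(y)\neq\theta_i(b)$ for all $\theta\in\Theta$, $i\in N$ and $b\in B$. The regular lotteries are open and dense in $\Delta$.

The next lemma says that agents who take turns, each making a strict improvement, can be led from anywhere to anywhere, even to a lottery which all of them find worse. A similar unravelling drives the traveller's dilemma \cite{Basu}.

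\begin{lemma}[Paths]
\label{paths}
Let $\theta\in\Theta$, let $i_1,i_2,\ldots$ list the agents cyclically, and let $O$ and $O'$ be nonempty open sets of full-support lotteries. For every sufficiently large $T$ there are regular lotteries $y_1,\ldots,y_{T-1}$ with $y_1\in O$, $y_{T-1}\in O'$, and
\[ \theta_{i_\ell}(y_\ell)>\theta_{i_\ell}(y_{\ell-1}) \qquad (2\leq\ell\leq T-1). \]
\end{lemma}
\begin{proof}
We first find $x_1,\ldots,x_n\in H$ with $\theta_i(x_i)>0$ and $\sum_i x_i=0$. There are two agents in different blocs, say $1$ and $2$. Take $x\in H$ with $\theta_1(x)>0>\theta_2(x)$. For $i\geq3$ take a very short $x_i\in H$ with $\theta_i(x_i)>0$, and put $x_2=-x$ and $x_1=x-\sum_{i\geq3}x_i$.

Now choose $p\in O$ and $q\in O'$, and let
\[ y_\ell=p+\frac{\ell}{T}(q-p)+\rho\,(x_{i_1}+\cdots+x_{i_\ell}). \]
The sum in brackets takes at most $n$ values. So for a small fixed $\rho>0$ and all large $T$, every $y_\ell$ is a full-support lottery, $y_1\in O$, and $y_{T-1}\in O'$. The increment $y_\ell-y_{\ell-1}=\rho x_{i_\ell}+(q-p)/T$ benefits $i_\ell$ once $T$ is large. All these conditions are open, so we may perturb the $y_\ell$ to make them regular.
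\end{proof}

\subsection{Arbitration}

A {\em claim} is a pair $(\theta,b)$ with $b\in F(\theta)$, and $V$ is the set of claims. We partition $V$ into {\em stations}. In case (D), two claims belong to the same station when they name the same lottery. In case (W), every claim is a station by itself. Let $b_P$ be the lottery named by the claims in station $P$.

For every $\theta$ we choose a {\em principal} claim $v(\theta)=(\theta,b)$, with station $P(\theta)$, in such a way that
\begin{equation}
\label{principal}
\mbox{if } Q\neq P(\theta), \mbox{ then } b_Q \mbox{ is not best for all agents at } \theta.
\end{equation}
In case (W) any choice will do. In case (D) at most one lottery is best for all agents at $\theta$. If there is such a lottery and it lies in $B$, then it lies in $F(\theta)$ by unanimity, and we choose it. Otherwise any choice will do.

Given a number $L\geq1$, the set $S$ of {\em announcements} consists of
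\begin{itemize}
\item the stations $P$,
\item the {\em objections} $(P,\theta)$, where $P$ is a station and $\theta\in\Theta$, and
\item the {\em rungs} $(P,r)$, where $P$ is a station and $1\leq r\leq L$.
\end{itemize}
A profile $s\in S^N$ is an {\em agreement} if it has the form $\bar P=(P,\ldots,P)$ for a station $P$, and a {\em dispute} otherwise. We write $(x,P_{-i})$ for the profile in which $i$ announces $x$ and all others announce $P$. The profiles $((P,\theta),P_{-i})$ are called {\em lone objections} to $P$.

In the following lemma, $G(s,v)$ is the lottery to be used when the announcements are $s$ and the designer believes the claim $v$.

\begin{lemma}[Arbitration]
\label{arbitration}
For large $L$ there is a function $G:S^N\times V\to\Delta$ such that $G(\bar P,v)=b_P$, $G(s,v)$ is regular for every dispute $s$, and the following hold.
\begin{enumerate}
\item[(a)] If $v=(\theta,b)\in P$, then $\theta_i(G((x,P_{-i}),v))<\theta_i(b)$ for all $i$ and all $x\neq P$.
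\item[(b)] If $b_P\notin F(\theta)$, then for every $v\in V$,
\[ \sum_{i\in N}\Big[\theta_i\big(G(((P,\theta),P_{-i}),v)\big)-\theta_i(b_P)\Big]>0. \]
\item[(c)] For every $\theta$, in the game with payoffs $\theta_i(G(s,v(\theta)))$, iterated removal of announcements which are strictly dominated by other announcements leaves every agent with $P(\theta)$ alone.
\item[(d)] In case (W), $G(s,v)$ does not depend on $v$ when $s$ is a lone objection.
\end{enumerate}
\end{lemma}
\begin{proof}
The values at agreements are prescribed. We define the others in three stages.

{\em Lone objections.} Fix a station $P$, a claim $v=(\theta',b)\in P$ and a state $\theta$. By (NWA), for each $i$ there is a full-support lottery $e_i$ with $\theta'_i(e_i)<\theta'_i(b)$. If $b\in F(\theta)$, let $c_i=e_i$. Otherwise, monotonicity gives an agent $j$ and a lottery $y$ with $\theta'_j(y)\leq\theta'_j(b)$ and $\theta_j(y)>\theta_j(b)$, and we let
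\[ c_j=(1-\rho)y+\rho e_j, \qquad c_i=(1-\rho)b+\rho e_i \quad (i\neq j). \]
In both cases $\theta'_i(c_i)<\theta'_i(b)$ for all $i$. In the second case we also have $\sum_i[\theta_i(c_i)-\theta_i(b)]>0$ when $\rho>0$ is small. Perturb the $c_i$ to regular lotteries, preserving these inequalities, and put
\[ G(((P,\theta),P_{-i}),v)=c_i. \]
For claims outside $P$, copy these values from one fixed claim in $P$. This gives (b) and (d), and it gives (a) when $x$ is an objection to $P$.

{\em Claims which are not principal.} Let $v=(\theta,b)\in P$ be such a claim. Every dispute $(x,P_{-i})$ which has no value yet receives a regular lottery which $i$ finds strictly worse than $b$ at $\theta$. One exists by (NWA). All other disputes without a value receive any regular lottery. This gives (a) for $v$.

{\em Principal claims.} Fix $\theta$, put $P=P(\theta)$, and write $G(s)$ for $G(s,v(\theta))$. We first fix the order in which announcements are to be removed, and then choose $G$ to fit this order.

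For a station $Q\neq P$, give $Q$ and the objections to $Q$ the {\em $Q$-level} $0$, give the rung $(Q,r)$ the $Q$-level $r$, and give $P$ the $Q$-level $L+1$. By (\ref{principal}) there is an agent $i_1$ for whom $b_Q$ is not best at $\theta$. List the agents cyclically as $i_1,i_2,\ldots$, and let $T=n(L+1)$. The {\em $Q$-phase} consists of $T$ steps. In step $\ell$, agent $i_\ell$ loses the announcements of his lowest remaining $Q$-level, and their {\em replacement} is the unique announcement of the next $Q$-level. We run the $Q$-phases one after another. In a final phase, each agent in turn loses all objections to $P$ and all rungs of $P$, with replacement $P$. After this, only $P$ is left.

For a profile $s\neq\bar P$, let the {\em step} of $s$ be the first step which removes one of its components. Let the {\em mover} of $s$ be the agent concerned, and let $s^+$ be obtained by substituting the replacement for that component. Either $s^+=\bar P$, or the step of $s^+$ is later than that of $s$. We shall arrange that for every $s\neq\bar P$, with mover $i$,
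\begin{equation}
\label{improve}
\theta_i(G(s))<\theta_i(G(s^+)).
\end{equation}
This proves (c), since it says that a removed announcement is strictly dominated by its replacement against all announcements still present. It also proves (a): starting from $(x,P_{-i})$, the map $s\mapsto s^+$ changes only the component of $i$, and it ends at $\bar P$.

Fix $Q\neq P$. For $0\leq\ell\leq T$, let $C_\ell$ be the set of profiles in which the $Q$-level of each agent's announcement equals the number of his occurrences among $i_1,\ldots,i_\ell$. Thus $C_0$ contains $\bar Q$ and the lone objections to $Q$, and $C_T=\{\bar P\}$. If $s\in C_{\ell-1}$, then the step of $s$ is step $\ell$ of the $Q$-phase, and $s^+\in C_\ell$. In particular, the sets $C_\ell$ with $\ell<T$ are disjoint from one another and from those of other phases. For $0<\ell<T$, every profile in $C_\ell$ contains a rung and so has no value yet.

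Give one fixed regular lottery to the profiles in $C_0$ which have no value yet. The values on $C_0$ are $b_Q$ and finitely many regular lotteries, so none is best for $i_1$. Hence the set $O$ of full-support lotteries which $i_1$ strictly prefers to all of them is nonempty. By (NWA), so is the set $O'$ of full-support lotteries which $i_T=i_n$ finds strictly worse than $b_P$. Neither set depends on $L$, and there are only finitely many pairs $(\theta,Q)$. So for large $L$, lemma \ref{paths} provides $y_1,\ldots,y_{T-1}$ for every such pair. Give the value $y_\ell$ to all of $C_\ell$. Then (\ref{improve}) holds on $C_0\cup\cdots\cup C_{T-1}$.

A lone objection $s$ to $P$ has $s^+=\bar P$, and (\ref{improve}) holds for it by the first stage. All profiles other than $\bar P$ which have not yet been considered are still without a value. We treat them in decreasing order of their steps, so that $G(s^+)$ is defined when we come to $s$. Since $s^+$ contains a rung or the announcement $P$, it is either a dispute or $\bar P$. Hence $G(s^+)$ is regular or equal to $b_P$, and in neither case is it worst for the mover of $s$. Let $G(s)$ be a regular lottery which the mover finds strictly worse.
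\end{proof}

\subsection{Elicitation}
\label{elicitation}

To find out which claim to believe, the designer holds many ballots, each with a small influence on the outcome, and penalises the first agents to dissent. This is the method of Abreu and Matsushima \cite{AM92}. The idea of making such incentives active only when the agents' messages conflict is taken from \cite{CKSX}. Here there are no fines, so a penalty on one agent also affects all the others, and it has no effect at all on the relative position of agents in the same bloc. The counting rule below is designed with this in mind.

In a {\em ballot}, every agent votes for a claim. Its {\em result} is a claim or the symbol $\bot$. Fix some $v_0\in V$.
\begin{itemize}
\item In case (D), the result is $v=(\theta,b)$ if the set of agents not voting for $v$ is contained in a bloc at $\theta$, and $\bot$ if there is no such $v$. Two different claims cannot both qualify, for then two blocs would cover $N$. Put $G(s,\bot)=G(s,v_0)$.
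\item In case (W), the result is $v$ if all agents vote for $v$, and $\bot$ if the votes differ. Put $G(s,\bot)=G(s,v_0)$ if $s$ is an agreement or a lone objection, and $G(s,\bot)=w$ otherwise.
\end{itemize}
In both cases, lemma \ref{arbitration}(b) remains true with $\bot$ in place of $v$. We also have the following property.
\begin{quote}
($*$) \ Let $v=(\theta,b)$, and suppose that the agents not voting for $v$ are contained in a bloc at $\theta$. Then the result $R$ satisfies $\theta_i(G(s,R))\leq\theta_i(G(s,v))$ for all $i$ and $s$. Moreover, $\theta_i(G(s,R))$ does not decrease if one of these agents changes his vote to $v$.
\end{quote}
In case (D) this holds because the result is always $v$. In case (W), no bloc equals $N$, so somebody votes for $v$. The result is then $\bot$ as long as anybody dissents, and $v$ when nobody does. By lemma \ref{arbitration}(d), $G(s,\bot)$ is either $G(s,v)$ or the worst outcome.

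We can now define the mechanism. A message of agent $i$ is a tuple
\[ m_i=(s_i,t_i,v_i^1,\ldots,v_i^K)\in S\times U\times V^K, \]
consisting of an announcement, a reported preference, and votes in $K$ ballots. Let $R^k$ be the result of ballot $k$. If $s$ is the agreement $\bar P$, then $g(m)=b_P$. If $s$ is a dispute, then
\begin{equation}
\label{outcome}
g(m)=\frac{1-\eps-\eta}{K}\sum_{k=1}^K G(s,R^k)+\frac{\eps}{n}\sum_{j\in N}d(t_j)+\frac{\eta}{2}\,(Z_1+Z_2).
\end{equation}

The penalties $Z_1$ and $Z_2$ are defined as follows. If $(t_1,\ldots,t_n)\notin\Theta$, both are the uniform lottery. If $(t_1,\ldots,t_n)=\theta\in\Theta$, let $X_k=\{j\mid v_j^k\neq v(\theta)\}$ be the set of dissenters in ballot $k$. For nonempty $X\subseteq N$, let $z_X$ be the average of the lotteries $z(\theta_j)$ over $j\in X$. Then $Z_1=z_{X_k}$ for the first $k$ with $X_k\neq\emptyset$, and $Z_1=z_N$ if there is no such $k$. The lottery $Z_2$ is an average over all $nK$ pairs $(j,k)$, where the pair $(j,k)$ contributes $z(\theta_j)$ if $j\in X_k$ and $z_N$ otherwise.

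It remains to fix the constants. Choose $\gamma\in(0,1]$ such that the following finitely many strict inequalities all hold with a margin of at least $\gamma$: those for $d$ and $z$ in lemma \ref{separation}, and those in lemma \ref{arbitration}(a)--(c). We also require $|\theta_i(G(s,v))-\theta_i(b)|\geq\gamma$ for all $\theta$, $i$, $v\in V$, $b\in B$ and disputes $s$, which is possible by regularity. Let
\[ \eps=\frac{\gamma}{4n},\qquad \eta=\frac{\eps\gamma}{2n},\qquad K>\frac{2n^2}{\eta\gamma}. \]
Since utilities lie in $[0,1]$ and $\eta<\eps$, every message profile satisfies
\begin{equation}
\label{approx}
\Big|\,\theta_i(g(m))-\frac1K\sum_{k=1}^K\theta_i(G(s,R^k))\,\Big|<2\eps .
\end{equation}

Let $\sigma$ be an equilibrium at $\theta$. A message in the support of $\sigma_i$ is {\em exposed} if it leads to a dispute with positive probability against $\sigma_{-i}$. A message of $i$ is {\em sincere} if $t_i=\theta_i$ and all its votes are for $v(\theta)$.

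\begin{lemma}[Elicitation]
\label{sincere}
Every exposed message is sincere.
\end{lemma}
\begin{proof}
Changing the report or the votes in a message has no effect on whether there is a dispute, and no effect on the outcome of an agreement. Hence there can be no such change to an exposed message which strictly benefits its sender in every dispute where it meets support messages of the others. Note that in such a dispute, all the messages involved are exposed.

Suppose that an exposed message of $i$ has $t_i\neq\theta_i$, and change the report to $\theta_i$. In a dispute, the first term of (\ref{outcome}) is unaffected. From the second term $i$ gains at least $\eps\gamma/n$, and from the third he loses at most $\eta<\eps\gamma/n$. This is impossible, so all exposed messages contain true reports.

Suppose next that some exposed message contains a vote other than $v(\theta)$. Let $k$ be the first ballot in which this happens for any exposed message, let $i$ be the sender, and change this vote to $v(\theta)$. Consider any dispute in which the message meets support messages of the others. The reports form the true state $\theta$, ballot $k$ is the first one with dissenters, and $X=X_k$ contains $i$. The change replaces one term $z(\theta_i)$ of $Z_2$ by $z_N$. This strictly benefits $i$, because there are at least two blocs. We show that the other effects are not negative in total.

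If $X$ is contained in the bloc of $i$, then before the change $Z_1=z(\theta_i)$. By lemma \ref{separation}, no lottery $z_{X'}$ is worse for $i$, so he does not lose from $Z_1$. By ($*$), he does not lose from the first term of (\ref{outcome}) either.

Otherwise $X$ contains an agent from another bloc. Then $Z_1$ changes from $z_X$ to $z_{X\setminus\{i\}}$, and
\[ \theta_i(z_{X\setminus\{i\}})-\theta_i(z_X)
=\frac{\theta_i(z_{X\setminus\{i\}})-\theta_i(z(\theta_i))}{|X|}
\geq\frac{\gamma}{|X|\,(|X|-1)}\geq\frac{\gamma}{n^2}. \]
So $i$ gains at least $\eta\gamma/(2n^2)>1/K$ from $Z_1$. Only the result of ballot $k$ can change, so he loses at most $1/K$ from the first term.

Thus the change strictly benefits $i$ in every such dispute, which is impossible.
\end{proof}

\subsection{Characterisation}

\begin{theorem}[Nash Implementation]
\label{nash}
Let the environment satisfy (D) or (W), and let $F$ satisfy (NWA). Then $F$ is implemented by a finite one-shot mechanism if and only if $F$ is monotonic. The mechanism can be chosen so that every element of $F(\theta)$ is the outcome of a pure equilibrium at $\theta$.
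\end{theorem}
\begin{proof}
Necessity is Maskin's argument. If $b\in F(\theta')\setminus F(\theta)$, then some equilibrium at $\theta'$ with outcome $b$ is not an equilibrium at $\theta$. A deviation which is profitable at $\theta$ yields the required $i$ and $y$.

For sufficiency we use the mechanism just defined. Fix the true state $\theta$.

First, let $b\in F(\theta)$, and let $P$ be the station of $v=(\theta,b)$. Suppose that every agent $i$ sends $(P,\theta_i,v,\ldots,v)$. The outcome is $b$, and a deviation which still announces $P$ changes nothing. If $i$ announces anything else, he remains the only possible dissenter from $v$ in each ballot. By ($*$), lemma \ref{arbitration}(a) and (\ref{approx}), his payoff is then less than $\theta_i(b)-\gamma+2\eps<\theta_i(b)$. So this is a pure equilibrium with outcome $b$.

Second, we show that disputes have probability zero in every equilibrium $\sigma$. Suppose they have positive probability. We claim that all support messages are then exposed. For if a support message $m_i$ is not exposed, it announces some station $Q$, and all other agents announce $Q$ with probability one. Since disputes occur, $i$ has another support message $m_i'$, announcing some $x\neq Q$. This message is exposed, and so is every support message of the other agents. By lemma \ref{sincere} they are all sincere. By (\ref{approx}), the payoff from $m_i'$ is therefore within $2\eps$ of $\theta_i(G((x,Q_{-i}),v(\theta)))$. This number differs by at least $\gamma>2\eps$ from $\theta_i(b_Q)$, the payoff from $m_i$. But two support messages must give the same payoff, and the claim follows.

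Hence all support messages are sincere, and every ballot has the result $v(\theta)$. Since disputes occur, $\sigma$ uses some announcement other than $P(\theta)$. Consider the first step in lemma \ref{arbitration}(c) which removes an announcement used by $\sigma$. Let the agent concerned substitute the dominating announcement for it, keeping his report and votes. By (\ref{approx}), he gains at least $\gamma-4\eps>0$ against every profile of support messages of the others. This is a contradiction.

Third, let $\sigma$ be any equilibrium. As there are no disputes, all agents announce the same station $P$ with probability one, and the outcome is $b_P$. Suppose that $b_P\notin F(\theta)$. For each $i$, consider the deviation which announces $(P,\theta)$ instead of $P$ and leaves the rest of each message as it is. At any support profile $m$, these $n$ deviations lead to the same results $R^1,\ldots,R^K$. Whatever these results are, lemma \ref{arbitration}(b) and (\ref{approx}) show that the gains of the $n$ deviators add up to at least $\gamma-2n\eps>0$. Taking expectations, one of the deviations is profitable. So $b_P\in F(\theta)$.
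\end{proof}

Note that only agreements occur in equilibrium. If $F$ takes its values in $A$, the designer therefore never has to draw a lottery on the equilibrium path. Note also that no veto power was not needed.

\section{Multi-Stage Mechanisms}
\label{multistage}

With a second stage, a subgame can play the role of an outcome whose value depends on the state. Such outcomes supply all the preference reversals which monotonicity asks for. We can therefore obtain the result for subgame-perfect equilibrium by applying theorem \ref{nash} twice.

\begin{theorem}[Subgame-Perfect Implementation]
\label{spe}
Let the environment satisfy (D) or (W), and let $F$ satisfy (NWA). Then $F$ is implemented by a finite mechanism if and only if $F$ is unanimous. Two stages suffice, and every element of $F(\theta)$ can be made the outcome of a pure equilibrium at $\theta$.
\end{theorem}
\begin{proof}
For necessity, let $b\in F(\theta')$ be best for all agents at $\theta$, and take an equilibrium at $\theta'$ with outcome $b$. In every maximal subtree which it reaches with probability zero, replace it by an equilibrium of that subtree at $\theta$. The outcome is still $b$. From a node reached with positive probability, play leads only to outcomes in the support of $b$, and these are best for everybody at $\theta$. So we have an equilibrium at $\theta$, and $b\in F(\theta)$.

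For sufficiency, call a function $\varphi:\Theta\to\Delta$ {\em interior} if all its values have full support. Viewed as a correspondence, an interior function satisfies (NWA). It is also monotonic. For if $\theta\neq\theta'$, then $\theta_i\neq\theta'_i$ for some $i$, lemma \ref{separation} gives $x\in H$ with $\theta_i(x)>0>\theta'_i(x)$, and we can take $y=\varphi(\theta')+\rho x$ for a small $\rho>0$. By theorem \ref{nash}, $\varphi$ is implemented by a finite one-shot mechanism $\Gamma_\varphi$.

Consider any $\theta$, $\theta'$ and $b\in F(\theta')\setminus F(\theta)$. By unanimity there is an agent $i$ with $\theta_i(b)<1$, and by (NWA) we have $\theta'_i(b)>0$. So there is an interior $\varphi$ with
\[ \theta'_i(\varphi(\theta'))<\theta'_i(b) \quad\mbox{and}\quad \theta_i(\varphi(\theta))>\theta_i(b). \]
Choose one such $\varphi$ for each triple $(\theta,\theta',b)$, and add these finitely many functions to $A$ as new outcomes. At any state $\tau$, the new outcome $\varphi$ gives agent $j$ the utility $\tau_j(\varphi(\tau))\in(0,1)$. The extension changes neither the blocs nor the best and worst outcomes. So (D) or (W) still holds, as does (NWA), and $F$ is now monotonic. By theorem \ref{nash}, some finite one-shot mechanism $g^+$ implements $F$ in the extended environment.

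We use $g^+$ as the first stage. For a message profile $m$ and a state $\tau$, let $\varphi_m(\tau)\in\Delta$ be obtained from $g^+(m)$ by substituting $\varphi(\tau)$ for each new outcome $\varphi$. If $g^+(m)$ gives no weight to new outcomes, the mechanism stops with the lottery $g^+(m)$. Otherwise $\varphi_m$ is interior, and the mechanism continues with $\Gamma_{\varphi_m}$.

At state $\tau$, every equilibrium of the continuation after $m$ has the outcome $\varphi_m(\tau)$, and there is a pure one. This outcome gives every agent the same utility as $g^+(m)$ does in the extended environment. Hence the first-stage strategies of the equilibria at $\tau$ are exactly the equilibria of $g^+$ at $\tau$. The outcomes of the latter form the set $F(\tau)$ and give no weight to new outcomes, so they are also the outcomes of the two-stage mechanism.
\end{proof}

Under (W), unanimity is vacuous. In such an environment, therefore, {\em every} correspondence satisfying (NWA) is implemented by a finite two-stage mechanism.

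The two theorems also settle the existence problem algorithmically. For rational data, monotonicity can be tested by solving one linear program for each agent, claim and state, and unanimity can be read off directly. So under our assumptions one can decide in polynomial time whether a finite mechanism of either kind exists. The lotteries chosen in the proofs are constrained only by strict inequalities and may be taken rational. The numbers $K$ and $L$, however, may be very large.

\section{Some Examples}
\label{examples}

\subsection{Solomon's Dilemma}

We use the formulation in \cite{Pauly}. A child can be given to Anne ($a$), given to Bess ($b$), or cut in two ($c$). The rankings, from best to worst, and the intended outcomes are as follows.
\[ \begin{array}{l|cc|c}
 & \mbox{Anne} & \mbox{Bess} & F \\ \hline
\mbox{Anne is the mother} & a\,b\,c & b\,c\,a & a \\
\mbox{Bess is the mother} & a\,c\,b & b\,a\,c & b
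\end{array} \]
No mechanism implements $F$ with these three outcomes. In the first state $a$ is Bess's only worst outcome, so Anne's equilibrium strategy must force $a$ whatever Bess does. Likewise, Bess's equilibrium strategy in the second state must force $b$. The two strategies cannot both exist.

The mechanism verified in \cite{Pauly} escapes this difficulty by introducing money. Suppose instead that we add one outcome $w$ which both women always rank strictly last, and fix any utilities consistent with the rankings. Then (W) and (NWA) hold. By theorem \ref{spe}, there is a finite two-stage mechanism without payments in which every subgame-perfect equilibrium, pure or mixed, gives the child to its mother with certainty.

\subsection{Worst Outcomes}

We now show that (NWA) cannot be dropped, even under the other hypotheses of Maskin's theorem. Jackson's example \cite{Jackson} also rests on an intended outcome which agents rank last, but it has two agents and uses indifference. With three agents the forcing argument above no longer applies as it stands, since two agents may be able to upset an outcome together although neither can do so alone. In a finite mechanism, it turns out that some equilibrium makes use of this ability.

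\begin{lemma}[Forcing]
\label{forcing}
Let $n=3$. Suppose that at $\theta$, the outcome $a$ is the only best outcome of agent $1$ and the only worst outcome of agents $2$ and $3$. If every equilibrium of a finite mechanism at $\theta$ has the outcome $a$, then agent $1$ has a pure strategy which yields $a$ whatever the others do.
\end{lemma}
\begin{proof}
Suppose he has none. For a profile $\sigma$, let $\pi(\sigma)$ be the probability that the final outcome is not $a$, and write $\theta_i(\sigma)$ for the payoff of $i$. There is a constant $\kappa>0$ such that
\[ 1-\theta_1(\sigma),\ \theta_2(\sigma),\ \theta_3(\sigma)\ \in\ [\kappa\pi(\sigma),\,\pi(\sigma)] \]
for all $\sigma$. Let $M$ bound the number of pure strategies of each agent, and let $\mu$ be the least positive value of $\pi$ on pure profiles. We identify a behaviour strategy with the distribution over pure strategies which it induces.

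Following Selten \cite{Selten}, we perturb the game. At each node, agents $2$ and $3$ must give every message probability at least $\alpha$, and agent $1$ must give every message probability at least $\beta$. Backward induction yields an equilibrium $\sigma$ of the perturbed game which is optimal for every agent at every node. Any limit of such profiles, as $\alpha,\beta\to0$, is a subgame-perfect equilibrium of the original game.

For every pure strategy $h$ of agent $1$, some pure reply avoids the outcome $a$ with positive probability. Hence $\pi(h,\sigma_2,\sigma_3)$ is bounded below by a positive number depending only on $\alpha$. Agent $1$ has a permitted strategy which equals $h$ with probability $1-O(\beta)$. So if $\beta$ is small enough in terms of $\alpha$, then writing $p=\pi(\sigma)>0$, we have for every pure $h$
\begin{equation}
\label{first}
\kappa p\leq1-\theta_1(\sigma)\leq\pi(h,\sigma_2,\sigma_3)+O(\beta)\leq2\pi(h,\sigma_2,\sigma_3).
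\end{equation}
For small $\alpha$, agent $j\in\{2,3\}$ can play any given pure strategy $x_j$ with probability at least $1/2$. His payoffs are nonnegative, so
\begin{equation}
\label{second}
p\geq\theta_j(\sigma)\geq\frac{\kappa}{2}\,\pi(x_j,\sigma_{-j}).
\end{equation}

Choose $h$ with $\sigma_1(h)\geq1/M$. By (\ref{first}) there are pure $x_2$ and $x_3$ with $\pi(h,x_2,x_3)\geq\mu$ and
\[ \sigma_2(x_2)\,\sigma_3(x_3)\geq\frac{\kappa p}{2M^2}. \]
Now $\pi(x_2,\sigma_{-2})\geq\mu\,\sigma_3(x_3)/M$, so (\ref{second}) gives $\sigma_3(x_3)\leq2Mp/(\kappa\mu)$. The same bound holds for $\sigma_2(x_2)$. Combining these inequalities and dividing by $p$, we get
\[ p\geq\frac{\kappa^3\mu^2}{8M^4}. \]
The bound is independent of $\alpha$ and $\beta$. In the limit we obtain an equilibrium whose outcome is not $a$, a contradiction.
\end{proof}

Recall that {\em no veto power} requires an outcome to be selected whenever it is best for at least $n-1$ agents.

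\begin{theorem}[Impossibility]
\label{counter}
There is an environment satisfying (D), with three agents, three outcomes, two states and strict preferences, and a monotonic social choice function satisfying no veto power, which no finite mechanism implements.
\end{theorem}
\begin{proof}
Take any utilities with the following rankings.
\[ \begin{array}{c|ccc|c}
 & 1 & 2 & 3 & F \\ \hline
\theta & a\,b\,c & c\,b\,a & b\,c\,a & a \\
\theta' & c\,a\,b & b\,c\,a & a\,c\,b & b
\end{array} \]
At each state the three agents have different best outcomes, so (D) and no veto power hold. Agent $1$ ranks $c$ below $a$ at $\theta$ and above $a$ at $\theta'$. Agent $2$ ranks $c$ below $b$ at $\theta'$ and above $b$ at $\theta$. So $F$ is monotonic.

Suppose that a finite mechanism implements $F$. By lemma \ref{forcing} at $\theta$, agent $1$ has a strategy which forces $a$. By the same lemma at $\theta'$, with agents $1$ and $2$ interchanged, agent $2$ has a strategy which forces $b$. Playing these two strategies together gives a contradiction.
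\end{proof}

Maskin's theorem provides an infinite mechanism for this rule. Theorem \ref{counter} shows that neither lotteries nor additional stages can make up for finiteness. On the other hand, theorem \ref{nash} applies as soon as we add an outcome which everybody ranks strictly last.

\subsection{Large Blocs}

The assumption on the environment cannot be dropped from theorem \ref{nash} either, even with three agents who never agree on a best outcome. We use a result of von Stengel and Koller \cite{vSK}. Consider a finite zero-sum game between a single adversary and a team whose members have identical payoffs and randomise independently. Then every profile of team strategies which maximises the team's guaranteed payoff is part of a Nash equilibrium.

Let $A=\{a,b\}$. Agent $1$ always prefers $a$, and agent $3$ always prefers $b$. Agent $2$ prefers $a$ at $\theta$ and $b$ at $\theta'$. Let $F$ select $a$ with probability $1/3$ at $\theta$ and with probability $2/3$ at $\theta'$. Being interior, $F$ is monotonic and satisfies (NWA), as in the proof of theorem \ref{spe}.

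Suppose that a finite one-shot mechanism implements $F$. In an equilibrium at $\theta'$, the strategies of agents $1$ and $2$ guarantee $a$ with probability at least $2/3$, since agent $3$ has no profitable deviation. At $\theta$, these two agents form a team against agent $3$. By the result just quoted, some equilibrium at $\theta$ then yields $a$ with probability at least $2/3$, a contradiction.

\section{Conclusions}

Under (NWA) and either (D) or (W), a designer who has lotteries at his disposal loses nothing by being confined to finite mechanisms, and he has no need of money. The conditions which are necessary for arbitrary mechanisms, monotonicity in one stage and unanimity in several, are already sufficient for finite ones. Every such specification is thus met by a loop-free program over a finite domain, all of whose equilibria are correct.

We have not characterised finite implementability in every environment. The examples of section \ref{examples} exhibit two obstructions, one caused by worst outcomes and one by large blocs, and it is open whether there are others. Our mechanisms also depend on the agents' cardinal utilities and use lotteries off the equilibrium path, so the corresponding problem for deterministic mechanisms remains. Finally, the mechanisms are large. For the purposes of verification it would be valuable to know how short a correct program can be.

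\begin{thebibliography}{20}

\bibitem{ADS}
D.~Abreu, P.~Dutta, and L.~Smith.
\newblock The folk theorem for repeated games: a {NEU} condition.
\newblock {\em Econometrica}, 62:939--948, 1994.

\bibitem{AM92}
D.~Abreu and H.~Matsushima.
\newblock Virtual implementation in iteratively undominated strategies: complete information.
\newblock {\em Econometrica}, 60:993--1008, 1992.

\bibitem{AM94}
D.~Abreu and H.~Matsushima.
\newblock Exact implementation.
\newblock {\em Journal of Economic Theory}, 64:1--19, 1994.

\bibitem{AS}
D.~Abreu and A.~Sen.
\newblock Subgame perfect implementation: a necessary and almost sufficient condition.
\newblock {\em Journal of Economic Theory}, 50:285--299, 1990.

\bibitem{Basu}
K.~Basu.
\newblock The traveler's dilemma: paradoxes of rationality in game theory.
\newblock {\em American Economic Review}, 84(2):391--395, 1994.

\bibitem{BO}
J.-P. Beno\^{\i}t and E.~Ok.
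\newblock Nash implementation without no-veto power.
\newblock {\em Games and Economic Behavior}, 64:51--67, 2008.

\bibitem{BMT}
D.~Bergemann, S.~Morris, and O.~Tercieux.
\newblock Rationalizable implementation.
\newblock {\em Journal of Economic Theory}, 146:1253--1274, 2011.

\bibitem{Bochet}
O.~Bochet.
\newblock Nash implementation with lottery mechanisms.
\newblock {\em Social Choice and Welfare}, 28:111--125, 2007.

\bibitem{CKR}
S.~Chatterji, T.~Kunimoto, and P.~Ramos.
\newblock Compellingness in {N}ash implementation.
\newblock Working paper, Singapore Management University, 2023.

\bibitem{CHKSW}
Y.-C. Chen, R.~Holden, T.~Kunimoto, Y.~Sun, and T.~Wilkening.
\newblock Getting dynamic implementation to work.
\newblock {\em Journal of Political Economy}, 131:285--387, 2023.

\bibitem{CKSX}
Y.-C. Chen, T.~Kunimoto, Y.~Sun, and S.~Xiong.
\newblock Maskin meets {A}breu and {M}atsushima.
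\newblock {\em Theoretical Economics}, 17:1683--1717, 2022.

\bibitem{Jackson}
M.~Jackson.
\newblock Implementation in undominated strategies: a look at bounded mechanisms.
\newblock {\em Review of Economic Studies}, 59:757--775, 1992.

\bibitem{JPS}
M.~Jackson, T.~Palfrey, and S.~Srivastava.
\newblock Undominated {N}ash implementation in bounded mechanisms.
\newblock {\em Games and Economic Behavior}, 6:474--501, 1994.

\bibitem{Maskin}
E.~Maskin.
\newblock Nash equilibrium and welfare optimality.
\newblock {\em Review of Economic Studies}, 66:23--38, 1999.

\bibitem{MR88}
J.~Moore and R.~Repullo.
\newblock Subgame perfect implementation.
\newblock {\em Econometrica}, 56:1191--1220, 1988.

\bibitem{MR90}
J.~Moore and R.~Repullo.
\newblock Nash implementation: a full characterization.
\newblock {\em Econometrica}, 58:1083--1099, 1990.

\bibitem{Pauly}
M.~Pauly.
\newblock Programming and verifying subgame-perfect mechanisms.
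\newblock arXiv:cs/0211002, 2002.

\bibitem{Selten}
R.~Selten.
\newblock Reexamination of the perfectness concept for equilibrium points in extensive games.
\newblock {\em International Journal of Game Theory}, 4:25--55, 1975.

\bibitem{vSK}
B.~von Stengel and D.~Koller.
\newblock Team-maxmin equilibria.
\newblock {\em Games and Economic Behavior}, 21:309--321, 1997.

\bibitem{Vartiainen}
H.~Vartiainen.
\newblock Subgame perfect implementation of voting rules via randomized mechanisms.
\newblock {\em Social Choice and Welfare}, 29:353--367, 2007.

\end{thebibliography}

\end{document}
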